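\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\hg}{\hat\gamma}
\newcommand{\hta}{\hat\tau}
\newcommand{\hx}{\hat\xi}
\newcommand{\hS}{\hat S}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\begin{document}
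\title[On the primitive equations with vertical viscosity]{On Sobolev well-posedness of the primitive equations with vertical viscosity and no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D primitive equations with only vertical viscosity and diffusivity between two no-slip walls. Without stratification this system is ill-posed in Sobolev spaces. We prove that it is locally well-posed in Sobolev spaces, with a finite loss of derivatives, if the Richardson number of the data everywhere exceeds a constant that depends only on the Prandtl number. No analyticity, smallness, or convexity or monotonicity of the velocity is required. Moreover, smooth solutions obeying this condition are limits, at rate $\eps^2$, of solutions of the Navier--Stokes--Boussinesq equations in a layer of depth $\eps$.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

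This article is concerned with a stratified fluid in a thin layer between two no-slip walls. After rescaling the layer to $\Omega=\T^2\times(0,1)$, the Navier--Stokes--Boussinesq equations become
\begin{align}\label{eq:NS}
\begin{split}
\p_t u+u\cdot\nabla u+w\p_z u+f_0u^\perp+\nabla p&=\nu\Delta_\eps u,\\
\eps^2(\p_t w+u\cdot\nabla w+w\p_z w-\nu\Delta_\eps w)+\p_z p&=\theta,\\
\p_t\theta+u\cdot\nabla\theta+w\p_z\theta&=\kappa\Delta_\eps\theta,\\
\di u+\p_z w&=0,\\
u=0,\quad w=0,\quad \theta&=\alpha z\quad\text{at } z=0,1.
\end{split}
\end{align}
Here $\nabla,\di,\Delta$ act in $x\in\T^2$, $\Delta_\eps=\eps^2\Delta+\p_z^2$, and $\eps\in[0,1]$ is the aspect ratio. The constants $\nu,\kappa,\alpha>0$ and $f_0\in\R$ are fixed. For $\eps=0$ we obtain the primitive equations with vertical dissipation, also called the hydrostatic Navier--Stokes equations.

When $\eps=0$, the term $w\p_zu$ and the pressure each lose a horizontal derivative. Horizontal viscosity compensates for this loss, and then both the Cauchy problem and the hydrostatic limit are well understood \cite{CT,CLT,LT}. Vertical viscosity does not. For constant temperature, Renardy \cite{Re} showed that the linearization around suitable shear flows is ill-posed in Sobolev spaces. The positive results assume analytic data \cite{PZZ,LLT}, or convex two-dimensional profiles of Gevrey regularity \cite{GMV,WWZ,GIM}.

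A stable stratification should improve matters. By the theorem of Miles and Howard \cite{Mi,How}, an inviscid shear flow has no growing modes if its Richardson number $\p_z\theta/|\p_zu|^2$ is at least $\frac14$. When this fails, the inviscid hydrostatic equations can be ill-posed \cite{BCE}. Sobolev well-posedness for stratified flows has been obtained with an additional thickness diffusivity \cite{BD}, and for a viscous, doubly periodic two-dimensional system \cite{LWD}. To our knowledge, neither well-posedness nor the hydrostatic limit has been proved for \eqref{eq:NS} in any class of finite regularity. The walls are a serious obstacle, since no-slip conditions can destabilize flows that are stable without viscosity.

We pursue two goals:
\begin{itemize}
\item We show that for $\eps=0$ the system \eqref{eq:NS} is well-posed in Sobolev spaces under the pointwise condition
\begin{equation}\label{eq:Ri}
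\p_z\theta\geq R\,|\p_zu|^2+c_0,
\end{equation}
where $R$ depends only on $\nu/\kappa$ and the \emph{margin} $c_0>0$ is arbitrary.
\item We show that the underlying estimates are uniform in $\eps$, and thereby justify the hydrostatic approximation.
\end{itemize}

Our approach has parallels with Zillinger's study \cite{Z} of the inviscid Boussinesq equations near Couette flow. There, stability is tested on the linearization around $x$-dependent traveling waves rather than around the shear. The algebraic growth of these waves is absorbed into unknowns, introduced in \cite{BBCD}, that move with the flow and carry half a derivative. A cut-off in time then limits the frequencies at which growth can occur. In the hydrostatic scaling, long times correspond to high horizontal frequencies, so the same waves bear on well-posedness.

\begin{lemma}[Traveling waves]\label{lem:waves}
Let $\eps=f_0=0$, $\nu=\kappa=1$, $S,N>0$ and $k\in\mathbb N$. Put $l(t)=l_0-Skt$ and $\phi=kx_1+l(t)z$. As long as $l>0$,
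\[
u=(Sz+a_1\cos\phi,\,0),\qquad w=-\tfrac kl a_1\cos\phi,\qquad \theta=N^2z+a_2\cos\phi
\]
solves the differential equations in \eqref{eq:NS} on $\T^2\times\R$, provided that
\[
\dot a_1=\tfrac kl(Sa_1-a_2)-l^2a_1,\qquad \dot a_2=\tfrac klN^2a_1-l^2a_2 .
\]
The quantity $\mathcal A=l\,(a_1^2+N^{-2}a_2^2-SN^{-2}a_1a_2)$ satisfies $\dot{\mathcal A}=-2l^2\mathcal A$.
\end{lemma}

We call $U=(u,\theta)$ \emph{admissible} if it satisfies the boundary conditions and $\di\int_0^1u\,dz=0$. Then $w=-\int_0^z\di u$. For $\eps=0$, the equations determine the formal time derivatives $U_j=\p_t^jU|_{t=0}$ from $U_0$, each at the cost of two spatial derivatives. The data are \emph{compatible to order $n$} if $U_1,\dots,U_n$ vanish on the walls.

\begin{theorem}[Well-posedness]\label{thm:wp}
There are absolute integers $4\le m\le n$ and a constant $R=R(\nu/\kappa)$ with the following property. Let $\eps=0$ and $K,c_0>0$. Let $U_0$ be admissible and compatible to order $n$, satisfy \eqref{eq:Ri}, and have $\|U_0\|_{H^{4n}(\Omega)}\le K$.

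Then \eqref{eq:NS} has a unique solution $U\in H^m((0,T)\times\Omega)$ with initial value $U_0$, and it satisfies \eqref{eq:Ri} with margin $c_0/2$. The time $T>0$ depends only on $K$, $c_0$ and the constants in \eqref{eq:NS}. Any two such solutions satisfy
\begin{equation}\label{eq:lip}
\|U-\tilde U\|_{H^4((0,T)\times\Omega)}\le C\|U_0-\tilde U_0\|_{H^{4n}(\Omega)} .
\end{equation}
If $U_0$ is smooth and compatible to all orders, then $U\in C^\infty([0,T]\times\overline\Omega)$.
\end{theorem}

\begin{theorem}[Hydrostatic limit]\label{thm:limit}
Let $T>0$ be arbitrary, and let $U\in C^\infty([0,T]\times\overline\Omega)$ solve \eqref{eq:NS} with $\eps=0$ and satisfy \eqref{eq:Ri}. There are $r,C>0$, which depend on $U$ only through $c_0$ and a fixed Sobolev norm, such that the following holds for $0<\eps\le r$.
\begin{enumerate}
\item There is a smooth solution $U^\eps$ of \eqref{eq:NS} on $[0,T]$ with
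\[
\|U^\eps-U\|_{H^4((0,T)\times\Omega)}\le C\eps^2 .
\]
\item Let $\tilde U$ be any smooth solution of \eqref{eq:NS} on some interval $[0,T']$ with
\[
\mu:=\sum_{j\le n}\|\p_t^j(\tilde U-U)(0)\|_{H^{2n}(\Omega)}\le r .
\]
Then $\tilde U$ extends to $[0,T]$, and $\|\tilde U-U\|_{H^4((0,T)\times\Omega)}\le C(\mu+\eps^2)$.
\end{enumerate}
\end{theorem}

Some remarks are in order:
\begin{itemize}
\item The velocity may have critical points and inflection points, and it may turn with height. The results of \cite{GMV,WWZ,GIM} concern unstratified fluids and are complementary to ours.
\item In the original variables the viscosity is $\nu\eps^2$, so the layer is as thick as a Prandtl layer. Theorem \ref{thm:limit} is thus a vanishing viscosity limit with no-slip conditions in finite regularity. Stratification plays a role similar to that of the magnetic field in \cite{LXY}.
\item We do not optimize $m$, $n$ or $R$, and we do not claim that $R=\frac14$ suffices. The proof needs $\nu,\kappa>0$. Theorem \ref{thm:limit} concerns well-prepared data and does not treat initial layers.
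\item Compatibility conditions are needed for regularity up to the corner $t=0$, $z\in\{0,1\}$. They hold at every time along any solution that is smooth up to the walls.
\item Dividing the energy by the intrinsic frequency is the idea behind the wave action \cite{BG} and Howard's substitution \cite{How}. Space-time estimates with a weight $e^{-\gamma t}$ go back to Kreiss \cite{Kr}. Our contribution is a weight of this type that is compatible with viscosity, walls, and arbitrary unsteady three-dimensional backgrounds.
\end{itemize}

The article is organized in three further sections:
\begin{itemize}
\item Section \ref{sec:waves} illustrates the weight on the traveling waves and defines it for general flows.
\item Section \ref{sec:linear} contains the main estimate, Proposition \ref{prop:main}, and solves the linearized problem.
\item Section \ref{sec:nonlinear} deduces both theorems by a Nash--Moser iteration.
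\end{itemize}

\subsection*{Notation}
Rescaling $t,u,\theta$ leaves the Richardson number and $\nu/\kappa$ unchanged, so we assume $\nu=1$. We write $\nabla_\eps=(\eps\nabla,\p_z)$, and $\p$ stands for the tangential derivatives $\p_t,\nabla$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R\times\Omega)$. The rest state is $U_*=(0,\alpha z)$.

Fix $T_1\geq3$, put $I=(-\infty,T_1)$, and define
\[
\|V\|_s=\|V\|_{H^s(I\times\T^2;H^4(0,1))},\qquad |g|_s=\|g\|_{H^s(I\times\T^2;H^2(0,1))}.
\]
A \emph{background} is an admissible $U$ on $\R\times\Omega$ that satisfies \eqref{eq:Ri} and equals $U_*$ for $|t|\ge T_1$. It need not solve any equation. We put
\[
D=\p_t+u\cdot\nabla,\qquad S=\p_zu,\qquad N=\sqrt{\p_z\theta},\qquad \delta=R^{-1/2},
\]
so that $|S|\le\delta N$ and $N^2\ge c_0$.

The expression $\p_z\theta-R|\p_zu|^2$ is concave in $U$, so \eqref{eq:Ri} is preserved by convex combinations. Hence an admissible $U$ satisfying \eqref{eq:Ri} on $[0,T]$ extends to a background with half the margin. It suffices to apply a linear extension operator in $t$ and to cut off $U-U_*$ close to $[0,T]$.

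Constants $C$ may depend on $c_0$, $T_1$, the constants in \eqref{eq:NS}, and $\|U-U_*\|_b$, where $b\ge8$ is a sufficiently large absolute integer. They never depend on $\eps$ or on the parameter $\gamma\ge1$.

\section{Traveling Waves, Weights and Good Unknowns}\label{sec:waves}

\subsection{A Toy Model and the Choice of Weight}

\begin{proof}[Proof of Lemma \ref{lem:waves}]
The phase $\phi$ is transported by the shear. The velocity of the wave is orthogonal to $(k,0,l)$, so the wave does not advect itself. With the pressure $N^2z^2/2+l^{-1}a_2\sin\phi$, the equations reduce to the stated system. Differentiating $\mathcal A$ and using $\dot l=-Sk$, all terms containing $k$ cancel.
\end{proof}

The rest of this subsection is motivation and is not used in the proofs. If $S<2N$, then $\mathcal A$ is comparable to $l$ times the energy of the wave. Take $l_0=(Sk)^{1/3}$. Then $l$ reaches $1$ before time $(Sk)^{-2/3}$, while $\mathcal A$ loses at most a factor $e^{2/3}$. The energy therefore grows by a factor of order $k^{1/3}$ in an arbitrarily short time, and a plain energy estimate cannot succeed.

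The factor $l$ in $\mathcal A$ is the hydrostatic form of the half derivatives in \cite{BBCD,Z}. For a general flow there is no preferred vertical frequency $l$. However, a fluid particle sees the wave oscillate with frequency $|\tau|\approx Nk/l$, so the weight $l$ may be replaced by $1/|\tau|$. The wave is overdamped once $l^2\geq|\tau|$, that is, once $|\tau|\le(Nk)^{2/3}$. We cut off the weight at this frequency.

\subsection{Coordinates Moving with the Flow}

Let $U$ be a background that is smooth in $(t,x)$. For each $z$ let $x=\Phi(t,y,z)$ be the horizontal flow, $\p_t\Phi=u(t,\Phi,z)$ and $\Phi|_{t=0}=y$. Put $A=\nabla_y\Phi$ and $\Gamma=A^{-1}\p_z\Phi$. In the coordinates $(t,y,z)$ the operators $D$, $\nabla$ and $\p_z$ become
\begin{equation}\label{eq:coord}
\p_t,\qquad A^{-T}\nabla_y,\qquad \p_z-\Gamma\cdot\nabla_y,\qquad\text{and}\qquad \p_t\Gamma=A^{-1}S .
\end{equation}
Let $(\tau,k)$ be dual to $(t,y)$, put $\xi=A^{-T}k$, and define the weight
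\[
\Lambda=\big(\gamma^6+\tau^6+N^4|\xi|^4\big)^{1/6}.
\]
It is comparable to $\Lambda_0=(\gamma^6+\tau^6+|k|^4)^{1/6}$. We use the normalized symbols
\[
\hg=\frac\gamma\Lambda,\qquad \hta=\frac\tau\Lambda,\qquad \hx=\frac{N\xi}{\Lambda^{3/2}},\qquad \hS=\frac SN .
\]
They satisfy
\begin{equation}\label{eq:hats}
\hg^6+\hta^6+|\hx|^4=1,\qquad \p_\tau\Lambda=\hta^5,\qquad |\hS|\le\delta .
\end{equation}

Let $\Sigma^r$ be the class of symbols $a(t,y,z,\tau,k)$ such that, uniformly in $\gamma$,
\[
|\p_{t,y,z}^{\beta}\p_\tau^j\p_k^{\beta'}a|\le C\Lambda_0^{\,r-j-3|\beta'|/2}.
\]
Thus $\Lambda\in\Sigma^1$, $\xi\in\Sigma^{3/2}$, and the normalized symbols lie in $\Sigma^0$. Let $\Op(a)$ be the quantization in $(t,y)$ with all derivatives on the left, so that $\nabla_y\Op(a)=\Op(ika)$. The variable $z$ is a parameter. We regard $\Op(a)$ as acting on functions of $(t,x,z)$ through $\Phi$, and we put
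\[
\Psi^r=\Op(\Sigma^r),\qquad \|h\|_{(r)}=\|\Op(\Lambda_0^r)h\| .
\]
These operators preserve vanishing on the walls. Moreover, $\|h\|_{(r-s)}\le C\gamma^{-s}\|h\|_{(r)}$ for $s\ge0$. We differentiate symbols at most twice in $z$, which involves at most three $z$-derivatives of $U$. All constants are therefore controlled by $\|U-U_*\|_b$.

\begin{lemma}\label{lem:calc}
Let $a\in\Sigma^r$ and $\tilde a\in\Sigma^{r'}$.
\begin{enumerate}
\item We have $\|\Op(a)h\|_{(s)}\le C\|h\|_{(s+r)}$ and
\[
\Op(a)\Op(\tilde a)-\Op(a\tilde a)\in\Psi^{r+r'-1},\qquad \Op(a)^*-\Op(a^*)\in\Psi^{r-1}.
\]
\item We have $\gamma+D=\Op(\gamma+i\tau)$, $\nabla-\Op(i\xi)\in\Psi^0$, and $[\nabla,\Psi^r]\subset\Psi^{r-1}\nabla+\Psi^r$.
\item We have $[\p_z,\Op(a)]-\Op(\p_\tau a\;S\cdot\xi)\in\Psi^r$.
\item If $r=0$ and $|a|\le M$, then $\|\Op(a)h\|\le2M\|h\|$ for large $\gamma$. If $a$ is scalar and $|a|\ge\Lambda^r/C$, then $\|h\|_{(r)}\le C\|\Op(a)h\|$ for large $\gamma$.
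\end{enumerate}
\end{lemma}

\begin{proof}
The metric $dt^2+dy^2+\Lambda_0^{-2}d\tau^2+\Lambda_0^{-3}dk^2$ is slowly varying and temperate, uniformly in $\gamma$, and its Planck function is $\Lambda_0^{-1}$. By \cite[Theorems 18.5.4, 18.5.10, 18.6.3]{Ho}, operators of order zero are bounded on $L^2$. By the same theorems, products and adjoints have the usual expansions, in which each term gains one order. The bounds pass to periodic functions by Bloch decomposition. This gives (1), and for a smooth function $c$ it gives
\begin{equation}\label{eq:comm}
[\Op(a),c]+i\Op(\p_\tau a\,\p_tc+\nabla_ka\cdot\nabla_yc)\in\Psi^{r-2}.
\end{equation}

Statement (2) follows from \eqref{eq:coord}. By \eqref{eq:coord}, the commutator in (3) equals $[\Op(a),\Gamma]\cdot\nabla_y$ modulo $\Psi^r$. Now apply \eqref{eq:comm}, noting that $\nabla_ka\in\Sigma^{r-3/2}$ and $\p_t\Gamma\cdot k=S\cdot\xi$.

For (4), put $\tilde a=(2M^2-a^*a)^{1/2}$. Then $\Op(a)^*\Op(a)+\Op(\tilde a)^*\Op(\tilde a)-2M^2$ lies in $\Psi^{-1}$, so its norm is $O(\gamma^{-1})$. Likewise $\Op(1/a)\Op(a)-1\in\Psi^{-1}$ in the second case.
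\end{proof}

To eliminate the pressure we need a weighted velocity that is exactly divergence free.

\begin{lemma}\label{lem:field}
Let $\di v+\p_zv_3=0$, and let $(v,v_3)$ vanish on the walls. Then there is a field $(\psi,\psi_3)$ with the same two properties such that
\begin{align*}
\psi&\in\Op(\Lambda^{-1})v-i\Op(\Lambda^{-2}\hta^5S)v_3+\Psi^{-2}v+\Psi^{-3}v_3+\Psi^{-4}\nabla v_3,\\
\psi_3&\in\Op(\Lambda^{-1})v_3+\Psi^{-2}v_3 .
\end{align*}
\end{lemma}

\begin{proof}
Let $J=\det A$. The Piola transform $\mathsf V=J(A^{-1}v-\Gamma v_3,\,v_3)$ is divergence free in $(y_1,y_2,y_3)=(y,z)$. The symbol $\Lambda$ depends on these variables only through a quartic form in $k$. Hence $\p_{y_j}\Lambda^{-1}=k\cdot\sigma_j$ for $j=1,2,3$, where each $\sigma_j$ is $\Lambda^{-7}$ times a horizontal vector of cubic forms in $k$. It follows that
\[
\tilde{\mathsf V}=\Op(\Lambda^{-1})\mathsf V+\Big(i\sum_{j=1}^3\Op(\sigma_j)\mathsf V_j,\ 0\Big)
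\]
is divergence free. Its inverse Piola transform is
\begin{align*}
\psi_3&=J^{-1}\Op(\Lambda^{-1})Jv_3,\\
\psi&=J^{-1}A\Big(\Op(\Lambda^{-1})JA^{-1}v-[\Op(\Lambda^{-1}),\Gamma]Jv_3+i\sum_j\Op(\sigma_j)\mathsf V_j\Big).
\end{align*}
Expand the commutator by \eqref{eq:comm}, using $\p_\tau\Lambda^{-1}=-\Lambda^{-2}\hta^5$ and $A\p_t\Gamma=S$. Both $\sigma_j$ and $\nabla_k\Lambda^{-1}$ are $\Lambda^{-7}$ times cubic forms. Their quantizations therefore lie in $\Psi^{-4}\nabla+\Psi^{-4}\subset\Psi^{-5/2}$. This gives the claim.
\end{proof}

\section{The Linearized Problem and Uniform Bounds}\label{sec:linear}

The linearization of \eqref{eq:NS} around a background, for the unknown $V=(v,\vartheta)$, is
\begin{align}\label{eq:lin}
\begin{split}
Dv+w\p_zv+v\cdot\nabla u+Sv_3+f_0v^\perp+\nabla q-\Delta_\eps v&=F,\\
\eps^2(Dv_3+w\p_zv_3+v\cdot\nabla w+v_3\p_zw-\Delta_\eps v_3)+\p_zq-\vartheta&=\eps F_3,\\
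D\vartheta+w\p_z\vartheta+v\cdot\nabla\theta+N^2v_3-\kappa\Delta_\eps\vartheta&=G,\\
\di v+\p_zv_3&=0,
\end{split}
\end{align}
with $v,v_3,\vartheta$ vanishing on the walls. We measure solutions by
\[
\cE(V)=\sum_{j=0,1}\|e^{-\gamma t}\p_z^j(v,\eps v_3,\vartheta)\|_{(-1/2)}+\|e^{-\gamma t}v_3\|_{(-3/2)} .
\]

\begin{proposition}[Main estimate]\label{prop:main}
There is $R=R(\kappa)$ with the following property. Let $U$ be a background that is smooth in $(t,x)$, let $\eps\in[0,1]$, and let $\gamma\ge C$. Then every solution of \eqref{eq:lin} with $e^{-\gamma t}V\in H^\infty(\R\times\T^2;H^2(0,1))$ satisfies
\[
\gamma^{1/2}\cE(V)\le C\cF,\qquad \cF:=\|e^{-\gamma t}(F,F_3,G)\|_{(-1/2)} .
\]
\end{proposition}

The proof occupies the next three subsections. The weight cancels the shear term $Sv_3$ at large $|\tau|$, at the price of commutators with the viscosity. We first show that the dissipation controls the quantities appearing in these commutators. We then show that they enter with a factor $\delta$.

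\subsection{The Test Identities}

Multiply all unknowns and forces by $e^{-\gamma t}$ without changing their names. Put $\varrho=\vartheta/N$ and $\zeta=\eps v_3$. Then
\begin{align}\label{eq:model}
\begin{split}
(\gamma+D)v+Sv_3+\nabla q-\Delta_\eps v&=\tilde F,\\
\eps(\gamma+D-\Delta_\eps)\zeta+\p_zq-N\varrho&=\eps\tilde F_3,\\
(\gamma+D)\varrho+Nv_3-\kappa\Delta_\eps\varrho&=\tilde G .
\end{split}
\end{align}
The new forces are combinations, with smooth coefficients, of the old forces, of $(v,\varrho,\zeta)$, and of $\nabla_\eps(v,\varrho,\zeta)$.

For a symbol $a$ and $h\in\{v,\varrho,\zeta\}$ we abbreviate
\[
ah=\Op(a)h,\qquad ah'=\Op(a\Lambda^{-1/2})\nabla_\eps h,\qquad a\eta=\Op(aN/\Lambda)v_3 .
\]
Here $a$ is always the product of all symbols in front of the unknown. The last component of $h'$ is denoted by $h_z'$. Accordingly, $\Psi^rh'$ means $\Psi^{r-1/2}\nabla_\eps h$, and $\Psi^r\eta$ means $\Psi^{r-1}v_3$. Let $\bff=(v,\varrho,\zeta,\eta,v',\varrho',\zeta')$ and
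\begin{gather*}
e=\|\hg^{1/2}(v,\varrho,\zeta)\|,\qquad d=\|(v',\varrho',\zeta')\|,\qquad H=\|\hg^{1/2}\eta\|,\\
X=\|\hx\cdot v\|,\qquad W=\|\hx\eta\|,\qquad Z=\|\hx\zeta\|,\qquad Y=\|\hta^2\hx\varrho\|+\|\hta^2\hx\otimes v\| .
\end{gather*}
Let $\cG$ be the sum of these seven quantities, and put
\[
E=\|(v,\varrho,\zeta)\|_{(-1/2)}+\|v_3\|_{(-3/2)}+\|\nabla_\eps(v,\varrho,\zeta)\|_{(-1)} .
\]
By Lemma \ref{lem:calc}, for large $\gamma$,
\begin{gather}
\|\Psi^r\bff\|_{(-r-1/2)}\le CE\le C\gamma^{-1/2}\cG,\label{eq:E}\\
\|\nabla_\eps(v,\varrho,\zeta)\|_{(-1/2)}+\|\nabla v_3\|_{(-5/2)}\le C\cG .\label{eq:G}
\end{gather}
In particular $\cE(V)\le C\cG$ and $\|(\tilde F,\tilde F_3,\tilde G)\|_{(-1/2)}\le C(\cF+\cG)$.

We call a term \emph{negligible} if it is bounded by $C\gamma^{-1/2}\cG(\cG+\cF)$. We write $\equiv$ for equality up to negligible terms. We write $\lesssim$ for an inequality that holds up to negligible terms and with a constant \emph{depending only on $\kappa$}. Three rules are used throughout.
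\begin{itemize}
\item By \eqref{eq:E}, $\langle\Psi^r\bff,\Psi^{r'}\bff\rangle$ is negligible if $r+r'\le-1$. So in a pairing of total order zero, symbols may be multiplied and moved from one side to the other as if they were functions.
\item The pairing of $\Psi^{-1/2}\bff$ with any function of norm at most $C\cG$ is negligible.
\item By a \emph{polynomial} we mean a polynomial in $\hg,\hta,\hx,\hS$ with numerical coefficients. By Lemma \ref{lem:calc}(4) it acts with a numerical norm, and each factor $\hS$ contributes a factor $\delta$.
\end{itemize}

Next we treat the viscous terms. For a polynomial $a$ define the polynomial
\[
a^\flat=\Lambda^2\,\p_\tau(a/\Lambda)\;\hS\cdot\hx .
\]
Let $h\in\{v,\varrho,\zeta\}$. By Lemma \ref{lem:calc} and $\p_zv_3=-\di v$, the following identities hold modulo $\Psi^{-1}\bff$:
\begin{align*}
\nabla_\eps(\Lambda^{-1}ah)&=\Lambda^{-1/2}\big(ah'+(0,a^\flat h)\big),\\
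\p_z(\Lambda^{-1}a\eta)&=\Lambda^{-1/2}\big(-ia\,\hx\cdot v+\Lambda^3\p_\tau(a\Lambda^{-2})\,\hS\cdot\hx\,\eta\big),\\
\eps\nabla(\Lambda^{-1}a\eta)&=i\Lambda^{-1/2}a\,\hx\zeta .
\end{align*}
For the same reasons,
\begin{equation}\label{eq:half}
\nabla_\eps\Psi^r(v,\varrho,\zeta,\eta)\subset\Psi^{r+1/2}\bff .
\end{equation}
Put $\cD(h,P)=\langle\nabla_\eps h,\nabla_\eps(\Lambda^{-1}P)\rangle$. For $h,\tilde h\in\{v,\varrho,\zeta\}$ we obtain
\begin{align}
\cD(h,a\tilde h)&\equiv\langle h',a\tilde h'\rangle+\langle h_z',a^\flat\tilde h\rangle,\label{eq:D1}\\
|\cD(h,a\eta)|&\lesssim d\,(X+W+Z).\label{eq:D2}
\end{align}
The bound \eqref{eq:D2} has an extra factor $\delta$ if $a$ contains a factor $\hS$.

Now let $P$ be a sum of polynomials applied to $v$, $\varrho$ and $\eta$. If $P$ is scalar, testing the last equation of \eqref{eq:model} with $\Lambda^{-1}P$ gives
\begin{equation}\label{eq:T}
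\langle(\hg+i\hta)\varrho+\eta,P\rangle+\kappa\cD(\varrho,P)\equiv0 .
\end{equation}
If $P$ is a horizontal vector, suppose that $(\psi,\psi_3)$ is divergence free, vanishes on the walls, and satisfies
\begin{equation}\label{eq:form}
\psi\in\Lambda^{-1}P+\Psi^{-2}(v,\varrho,\eta)+\Psi^{-4}\nabla v_3,\qquad \psi_3\in\Lambda^{-1}a_3v_3+\Psi^{-2}v_3
\end{equation}
for a polynomial $a_3$. Testing the first two equations of \eqref{eq:model} with this field removes $q$ and gives
\begin{multline}\label{eq:M}
\langle(\hg+i\hta)v+\hS\eta,P\rangle+\langle(\hg+i\hta)\zeta,a_3\zeta\rangle-\langle\varrho,a_3\eta\rangle\\
+\cD(v,P)+\cD(\zeta,a_3\zeta)\equiv0 .
\end{multline}

Let us check that the omitted terms are negligible. The forces contribute at most $C(\cF+\cG)E$. Let $\rho$ be a remainder in $\psi$ or $\eps\psi_3$. By \eqref{eq:E}, \eqref{eq:G} and \eqref{eq:half}, we have $\|\rho\|_{(3/2)}\le C\cG$ and $\|\nabla_\eps\rho\|_{(1/2)}\le CE$. The terms $(\gamma+D)(v,\zeta)$ and $Sv_3$ are bounded by $CE$ in $\|\cdot\|_{(-3/2)}$. So $\rho$ contributes at most $CE\cG$. The pairing of $N\varrho$ with the remainder in $\psi_3$ is covered by the first rule.

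\subsection{Control by the Dissipation}

\begin{lemma}\label{lem:aux}
If $\delta$ is small in terms of $\kappa$, then $\cG^2\lesssim d^2+e^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: $Z$ and $X$.} Both $Z^2$ and $\langle i\hx\eta,\Lambda^{-1/2}\eps\nabla\zeta\rangle$ are quadratic forms in $\zeta$ of order zero with principal symbol $|\hx|^2$. Hence
\begin{equation}\label{eq:Z}
Z^2\lesssim Wd .
\end{equation}
Let $\mathsf T=\Op(N^2\Lambda^{-3})$. Using $\di v=-\p_zv_3$, an integration by parts and Lemma \ref{lem:calc}(3), we get
\begin{align*}
X^2&\equiv\langle\di v,\mathsf T\di v\rangle=\langle v_3,\p_z\mathsf T\di v\rangle\\
&\equiv\langle\eta,i\hx\cdot v_z'\rangle-\langle\eta,3i\hta^5(\hS\cdot\hx)\,\hx\cdot v\rangle .
\end{align*}
The remainder $\langle v_3,\Psi^{-3}\di v\rangle$ equals $\langle\Psi^{-1/2}\eta,\hx\cdot v\rangle$ up to negligible terms, and so it is negligible. Thus $X^2\lesssim Wd+\delta WX$, and therefore
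\begin{equation}\label{eq:X}
X^2\lesssim Wd+\delta^2W^2 .
\end{equation}

\emph{Step 2: $W$.} Taking $P=|\hx|^2\eta$ in \eqref{eq:T} gives
\[
W^2\lesssim|\langle\varrho,\hta|\hx|^2\eta\rangle|+eW+d(X+W+Z).
\]
To bound the first term, let $\mathsf T=\Op(N^2\Lambda^{-4}\hta)$ and
\[
\psi=\p_z\mathsf T\nabla v_3=-\mathsf T\nabla\di v+[\p_z,\mathsf T]\nabla v_3,\qquad \psi_3=-\di\mathsf T\nabla v_3 .
\]
This field is divergence free. It vanishes on the walls because both $v$ and $v_3$ do. By Lemma \ref{lem:calc} it has the form \eqref{eq:form} with
\[
P=\hx\,\big(\hta\,\hx\cdot v+i(1-5\hta^6)\,\hS\cdot\hx\,\eta\big),\qquad a_3=\hta|\hx|^2 .
\]
Since $P$ is parallel to $\hx$, the first term of \eqref{eq:M} is $\lesssim(X+\delta W)^2$. The second is $\lesssim Z^2$. Moreover, $(\hta\hx\otimes\hx)^\flat v$ is a polynomial multiple of $\hx\cdot v$, and $a_3^\flat\zeta$ is a polynomial multiple of $\hx\zeta$. So \eqref{eq:M}, \eqref{eq:D1} and \eqref{eq:D2} yield
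\[
W^2\lesssim(X+\delta W)^2+Z^2+(d+e)(d+X+W+Z).
\]
Combining this with \eqref{eq:Z} and \eqref{eq:X}, for small $\delta$ we obtain
\[
X^2+W^2+Z^2\lesssim d^2+e^2 .
\]

\emph{Step 3: $H$.} Taking $P=\hg\eta$ in \eqref{eq:T} gives $H^2\lesssim eH+d(X+W+Z)$.

\emph{Step 4: $Y$.} Take $P=a\varrho$ in \eqref{eq:T}, with $a=i\hta^3|\hx|^2$. Then
\[
a^\flat=i\hta^2|\hx|^2(3-7\hta^6)\,\hS\cdot\hx
\]
is a multiple of $\hta^2\hx$. Therefore
\[
\|\hta^2\hx\varrho\|^2\lesssim e^2+d^2+(W+d)Y .
\]
For the velocity we use the field
\[
\psi=\nabla^\perp\Op(-iN^2\Lambda^{-4}\hta^3)\nabla^\perp\cdot v,\qquad \psi_3=0,
\]
for which $P=i\hta^3\hx^\perp(\hx^\perp\cdot v)$ and $a_3=0$. Then \eqref{eq:M} gives the same bound for $\|\hta^2\hx^\perp\cdot v\|^2$. Finally,
\[
\|\hta^2\hx\otimes v\|^2\equiv\|\hta^2\hx^\perp\cdot v\|^2+\|\hta^2\hx\cdot v\|^2,
\]
and the last term is $\lesssim X^2$. Young's inequality and Step 2 complete the proof.
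\end{proof}

\subsection{The Main Cancellation}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The field of Lemma \ref{lem:field} has the form \eqref{eq:form} with
\[
P=v-i\hta^5\hS\eta,\qquad a_3=1 .
\]
We add the real part of \eqref{eq:M} for this field to the real part of \eqref{eq:T} for $P=\varrho$. The buoyancy terms $\mp\re\langle\varrho,\eta\rangle$ cancel. The terms $\langle i\hta h,h\rangle$ and $\langle\hS\eta,i\hta^5\hS\eta\rangle$ have negligible real part. The shear terms combine to
\[
\re\langle\hS\eta,v\rangle+\re\langle i\hta v,-i\hta^5\hS\eta\rangle\equiv\re\langle(1-\hta^6)\hS\eta,v\rangle .
\]
The terms with $\hg$ give $e^2$ up to $O(\delta eH)$. Since $1^\flat=-\hta^5\hS\cdot\hx$, by \eqref{eq:D1} and \eqref{eq:D2} the viscous terms give
\[
\|v'\|^2+\|\zeta'\|^2+\kappa\|\varrho'\|^2+O\big(\delta d(X+W+Y+Z)\big).
\]
By \eqref{eq:hats} we have $1-\hta^6=\hg^6+|\hx|^4$. We split
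\[
|\hx|^4\hS=|\hx|^2(\hS\cdot\hx)\,\hx+\pi,\qquad \pi=|\hx|^2(\hS\cdot\hx^\perp)\,\hx^\perp .
\]
The part with $\hg^6$ contributes $O(\delta eH)$, and the part parallel to $\hx$ contributes $O(\delta WX)$. Thus
\begin{equation}\label{eq:almost}
e^2+d^2\lesssim\delta\cG^2+|\re\langle\eta,\pi\cdot v\rangle| .
\end{equation}

The last term involves the component of $v$ orthogonal to $\hx$, which feels no restoring force and is not controlled by Lemma \ref{lem:aux}. Here we use the combination $v-\hS\varrho$, which is suggested by the potential vorticity. Take the field
\[
\psi=\nabla^\perp\Op\big(-iN\Lambda^{-5/2}|\hx|^2\,\hS\cdot\hx^\perp\big)\varrho,\qquad \psi_3=0,
\]
for which $P=\pi\varrho$ and $a_3=0$. Then \eqref{eq:M}, and \eqref{eq:T} with $P=\pi\cdot(v-\hS\varrho)$, read
\begin{align*}
\langle(\hg+i\hta)v+\hS\eta,\pi\varrho\rangle+\cD(v,\pi\varrho)&\equiv0,\\
\langle(\hg+i\hta)\varrho+\eta,\pi\cdot(v-\hS\varrho)\rangle+\kappa\cD\big(\varrho,\pi\cdot(v-\hS\varrho)\big)&\equiv0 .
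\end{align*}
In the sum of the real parts, the terms with $i\hta$ cancel, and so do the terms pairing $\eta$ with $\varrho$. Since $|\pi|\le\delta$ and $\pi^\flat=-7\hta^5(\hS\cdot\hx)\pi$, what remains is
\[
|\re\langle\eta,\pi\cdot v\rangle|\lesssim\delta\,(e^2+d^2+dY).
\]

Together with \eqref{eq:almost} and Lemma \ref{lem:aux}, this shows that $\cG^2\lesssim\delta\cG^2$. We now fix $\delta$, and hence $R$, in terms of $\kappa$ so that the right-hand side can be absorbed. Then
\[
\cG^2\le C\gamma^{-1/2}\cG(\cG+\cF).
\]
For large $\gamma$ we conclude that $\cE(V)\le C\cG\le C\gamma^{-1/2}\cF$.
\end{proof}

\subsection{Higher Regularity and Existence}

Let $\mathbb Ph=h-\nabla\Delta^{-1}\di\int_0^1h\,dz$ and $\mathsf D=\p_t+u\cdot\nabla+w\p_z$. For admissible $U$, the system \eqref{eq:NS} is equivalent to $\cN_\eps(U)=0$, where
\[
\cN_\eps(U)=\begin{pmatrix}\mathbb P\big[\mathsf Du+f_0u^\perp-\Delta_\eps u+\nabla\int_0^z\big(\theta-\eps^2(\mathsf Dw-\Delta_\eps w)\big)\big]\\[2pt] \mathsf D\theta-\kappa\Delta_\eps\theta\end{pmatrix}.
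\]
We write
\[
\cN_\eps(U+V)=\cN_\eps(U)+L_UV+B(V,V),
\]
where $B$ is symmetric and bilinear and contains no time derivatives. Then $L_{U+V}=L_U+2B(V,\cdot)$. The equation $L_UV=(F,G)$ is \eqref{eq:lin} with $F_3=0$. The maps $L_U$ and $B$ lose at most four tangential derivatives from $\|\cdot\|_s$ to $|\cdot|_s$, and they obey the usual tame product estimates uniformly in $\eps$.

Fix $t_0\in[-1,0]$. Let $\cX^s$ be the space of differences $V$ of admissible pairs with $\|V\|_s<\infty$. Let $\cY^s$ be the space of $g=(F,G)$ with $\mathbb PF=F$ and $|g|_s<\infty$. In both spaces we require the functions to vanish for $t<t_0$.

\begin{proposition}\label{prop:tame}
Let $U$ be a background, let $\eps\in[0,1]$, and let $s\ge6$.
\begin{enumerate}
\item If $V\in\cX^6$ and $L_UV=0$ for $t<t_1$, then $V=0$ for $t<t_1$.
\item If $\|U-U_*\|_{s+b}<\infty$ and $g\in\cY^{s+b}$, there is $V\in\cX^s$ with $L_UV=g$ and
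\[
\|V\|_s\le C_s\big(|g|_{s+b}+\|U-U_*\|_{s+b}\,|g|_b\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Tangential derivatives.} Let $U$ and $V$ be as in Proposition \ref{prop:main}, with $L_UV=g$. For $s\ge2$ put
\[
\cE_s=\sum_{|\beta|\le s}\cE(\p^\beta V),\qquad [h]_s=\sum_{|\beta|\le s}\|e^{-\gamma t}\p^\beta h\| .
\]
The terms of \eqref{eq:lin} with variable coefficients have the form $c\,\mathcal V$, where
\[
\mathcal V=\big(v,\ v_3,\ \nabla(v,\eps v_3,\vartheta),\ \p_z(v,\eps v_3,\vartheta)\big).
\]
In the second equation this holds after division by $\eps$. The coefficients satisfy $\|c\|_{W^{s,\infty}}\le C_s(1+\|U-U_*\|_{s+4})$, where only tangential derivatives are counted.

Since $\Lambda_0\le C(|\gamma+i\tau|+|k|)$, we have $\|e^{-\gamma t}h\|_{(r+1)}\le C\|e^{-\gamma t}\p h\|_{(r)}$. Consequently
\[
\sum_{|\beta|\le s-1}\|e^{-\gamma t}\p^\beta\mathcal V\|_{(-1/2)}+[\mathcal V]_{s-2}\le C_s\cE_s .
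\]
We apply Proposition \ref{prop:main} to $\p^\beta V$ for $|\beta|\le s$. The commutator terms with exactly one derivative on $c$ are bounded by $C_s\cE_s$ in $\|\cdot\|_{(-1/2)}$. The other terms we estimate in $L^2$. By interpolation they are bounded by
\[
C_s\big(\|c\|_{W^{2,\infty}}[\mathcal V]_{s-2}+\|c\|_{W^{s,\infty}}[\mathcal V]_0\big).
\]
Hence
\[
\gamma^{1/2}\cE_s\le C_s\big([g]_s+\cE_s+\|U-U_*\|_{s+4}\,\cE_2\big).
\]
We absorb $\cE_s$, first for $s=2$ and then in general. For all $\gamma\ge\gamma_s$ this gives
\begin{equation}\label{eq:tan}
[(V,\p_zV)]_{s-1}\le C_s\big([g]_s+\|U-U_*\|_{s+4}[g]_2\big).
\end{equation}
The threshold $\gamma_s$ and the constant $C_s$ depend on $U$ only through $c_0$ and $\|U-U_*\|_b$.

\emph{Proof of (1).} By tangential mollification of $U$ and $V$, the case $s=2$ of \eqref{eq:tan} applies to $\chi V$. Here $\chi(t)$ equals $1$ for $t\le t_2<t_1$ and vanishes near $t_1$. Nonnegative mollifiers preserve \eqref{eq:Ri}. Since $L_U(\chi V)$ is supported in $t\ge t_2$, we get $\|e^{-\gamma t}\chi V\|\le Ce^{-\gamma t_2}$ with a constant independent of $\gamma$. Letting $\gamma\to\infty$ shows that $V=0$ for $t<t_2$.

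\emph{Normal derivatives.} Fix $\gamma=\gamma_s$, so that the weight $e^{-\gamma t}$ is harmless on $[t_0,T_1]$. We have $\p_zv_3=-\di v$ and $\p_z^2v_3=-\di\p_zv$. So the second and third equations of \eqref{eq:lin} express $\p_zq$ and $\p_z^2\vartheta$ through quantities bounded in \eqref{eq:tan}.

Next, multiply the first equation by $z(1-z)$ and integrate in $z$. Since
\[
\int_0^1z(1-z)\p_z^2v\,dz=-2\int_0^1v\,dz,
\]
this bounds a vertical average of $\nabla q$. Together with the bound for $\nabla\p_zq$, it bounds $\nabla q$. The first equation then bounds $\p_z^2v$. Differentiating the equations twice in $z$ bounds $\p_z^3V$ and $\p_z^4V$. Each step is tame, uniform in $\eps$, and costs a fixed number of tangential derivatives. This gives the estimate in (2) for $b$ large enough.

\emph{Existence.} Extend $g$ beyond $T_1$ with compact support. Suppose first that $\eps>0$ and that $U$ and $g$ are smooth in $(t,x)$. Then \eqref{eq:lin} is a Stokes--heat system with bounded lower order terms. Galerkin's method gives a solution that vanishes for $t<t_0$ and is smooth in $(t,x)$. For large $t$ we have $U=U_*$ and $g=0$, and the energy $\int_\Omega(|v|^2+\eps^2|v_3|^2+|\vartheta|^2/\alpha)$ of each tangential derivative is nonincreasing. So the estimates above apply. They are uniform, so we may pass to weak limits, first as $\eps\to0$ when needed, and then in a mollification of $U$ and $g$.
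\end{proof}

\section{On the Nonlinear Problem}\label{sec:nonlinear}

The loss of derivatives in Proposition \ref{prop:tame} is handled by Moser's iteration \cite{Mo}, which we include for completeness. We set
\[
m=3b,\qquad n_0=26b,\qquad n=n_0+5 .
\]

\begin{proposition}\label{prop:NM}
Let $U$ be a background with $\|U-U_*\|_{n_0}\le K$. There are $r,C>0$, independent of $\eps\in[0,1]$ and depending on $U$ only through $K$ and $c_0$, such that the following holds. For each $g\in\cY^{n_0}$ with $|g|_{n_0}\le r$ there is $V\in\cX^m$ with
\[
\cN_\eps(U+V)=\cN_\eps(U)+g\quad\text{for } t\le T_1-1,
\]
and with $\|V\|_m\le1$ and $\|V\|_6\le C|g|_{n_0}$. If $U$ and $g$ are smooth in $(t,x)$, then $V\in\cX^s$ for all $s$.
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(-T_1,T_1)$ equal $1$ on $[-1,T_1-1]$, and put
\[
\cP(V)=L_UV+\chi B(V,V)-g .
\]
Then $\cP'(V)=L_{U+\chi V}$. If $\|V\|_{3b}$ is small, then $U+\chi V$ is a background with margin $c_0/2$.

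Let $\mathsf S_\lambda$ be convolution in $(t,x)$, at scale $1/\lambda$, with a Schwartz kernel that is supported in $t\ge0$, has integral one, and has all other moments zero. It preserves the spaces $\cX^s$. For $s'\ge s$ it satisfies
\[
\|\mathsf S_\lambda h\|_{s'}\le C\lambda^{s'-s}\|h\|_s,\qquad \|h-\mathsf S_\lambda h\|_s\le C\lambda^{s-s'}\|h\|_{s'} .
\]
Put $\lambda_{j+1}=\lambda_j^{3/2}$, $V_0=0$ and $V_{j+1}=V_j-\mathsf S_{\lambda_j}h_j$, where $h_j$ solves $\cP'(V_j)h_j=\cP(V_j)$.

Let $r_j=|\cP(V_j)|_{2b}$ and $M_j=1+\|V_j\|_{n_0}$. As long as $\|V_j\|_{3b}$ is small, Proposition \ref{prop:tame} gives $\|h_j\|_b\le Cr_j$ and $\|h_j\|_{n_0-2b}\le CM_j$. We also have
\[
\cP(V_{j+1})=\cP'(V_j)(1-\mathsf S_{\lambda_j})h_j+\chi B(\mathsf S_{\lambda_j}h_j,\mathsf S_{\lambda_j}h_j).
\]
Therefore
\begin{gather*}
\|V_{j+1}-V_j\|_{3b}\le C\lambda_j^{2b}r_j,\qquad M_{j+1}\le C\lambda_j^{2b}M_j,\\
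r_{j+1}\le C\lambda_j^{-21b}M_j+C\lambda_j^{4b}r_j^2 .
\end{gather*}
Take $\lambda_0$ large and $r=\lambda_0^{-10b}$. By induction,
\[
M_j\le\lambda_j^{5b},\qquad r_j\le\lambda_j^{-10b},\qquad \|V_{j+1}-V_j\|_{3b}\le C\lambda_j^{-8b},
\]
and in particular $\|V_j\|_{3b}$ stays small. So $V_j$ converges in $\cX^m$ to a zero $V$ of $\cP$. Since $L_{U+\chi V/2}V=g$, Proposition \ref{prop:tame} gives the bound for $\|V\|_6$.

In the smooth case, $1+\|V_{j+1}\|_s\le C_s\lambda_j^{2b}(1+\|V_j\|_s)$ for every large $s$. Hence $\|V_j\|_s\le C_s\lambda_j^{5b}$. Interpolating between the indices $3b$ and $2s$ gives $\|V_{j+1}-V_j\|_s\le C_s\lambda_j^{-b/4}$, which is summable.
\end{proof}

From now on $\chi$ denotes a cut-off with values in $[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.

\begin{proof}[Proof of Theorem \ref{thm:wp}]
\emph{Existence.} Take $t_0=0$. The functions $U_0,\dots,U_n$ are bounded in $H^{2n}(\Omega)$. Put
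\[
U^a=U_*+\chi(t/T_0)\Big(\sum_{j\le n}\frac{t^j}{j!}U_j-U_*\Big).
\]
By compatibility, $U^a$ is admissible. Note that $\alpha=\int_0^1\p_z\theta_0\,dz\ge c_0$. So for small $T_0=T_0(K,c_0)$, the function $U^a$ is a background with margin $3c_0/4$, and $\|U^a-U_*\|_n\le C$.

The residual $\cN_0(U^a)$ is bounded in $|\cdot|_{n_0+1}$, and its time derivatives of order less than $n$ vanish at $t=0$. Hence
\[
g=-1_{t>0}\,\chi(t/T)\,\cN_0(U^a)
\]
satisfies $|g|_{n_0}\le CT$. For small $T$, Proposition \ref{prop:NM} gives a solution $U=U^a+V$ on $[0,T]$, with margin $c_0/2$ and initial value $U_0$. Solving the equations for $\p_z^2U$ repeatedly trades one tangential derivative for one normal derivative. This bounds $U$ in $H^m((0,T)\times\Omega)$.

If the data are smooth and compatible to all orders, we add to the sum defining $U^a$ the terms $\chi(t/\epsilon_j)t^jU_j/j!$ for $j>n$. As in Borel's lemma, for rapidly decreasing $\epsilon_j$ their sum is smooth and as small as we like in $\|\cdot\|_n$. Then $U^a$ and $g$ are smooth, and so is $U$, on the same time interval.

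\emph{Uniqueness.} Since $\cN_0$ is quadratic, two solutions satisfy
\[
L_{\bar U}(U-\tilde U)=0,\qquad \bar U=\tfrac12(U+\tilde U).
\]
Suppose that $U$ is the solution just constructed, and that $\tilde U\in H^m$ agrees with it on $[0,t_1]$ for some $t_1\ge0$. Then $\bar U$ satisfies \eqref{eq:Ri} with a positive margin slightly beyond $t_1$, so it extends from there to a background. The time derivatives of $U$ and $\tilde U$ at $t=0$ agree, so the difference extends by zero to $t<0$ with the regularity of $\cX^6$. By Proposition \ref{prop:tame}(1), the two solutions agree beyond $t_1$. Hence they agree on $[0,T]$.

\emph{Lipschitz bound.} For two solutions as in the theorem, $\bar U$ satisfies \eqref{eq:Ri} on $[0,T]$ by concavity, and we extend it to a background. Put
\[
V^a=\chi(t)\sum_{j\le n}\frac{t^j}{j!}(U_j-\tilde U_j),\qquad g=-1_{t>0}L_{\bar U}V^a .
\]
Then $g\in\cY^{b+6}$ and
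\[
\|V^a\|_6+|g|_{b+6}\le C\|U_0-\tilde U_0\|_{H^{4n}} .
\]
For $t<T$, the function $1_{t>0}(U-\tilde U-V^a)$ solves $L_{\bar U}V=g$. Both parts of Proposition \ref{prop:tame} together give \eqref{eq:lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Take $T_1=T+3$. Extend $U$ to a smooth background that equals $U_*$ for $t\le-1$.

For (1), take $t_0=-1$ and $g=\cN_0(U)-\cN_\eps(U)$. This function vanishes for $t<-1$, and $|g|_{n_0}\le C\eps^2$. For small $\eps$, Proposition \ref{prop:NM} gives $V$ with $\|V\|_6\le C\eps^2$ and $\cN_\eps(U+V)=\cN_0(U)$. The right-hand side vanishes on $[0,T]$, so $U^\eps=U+V$ solves \eqref{eq:NS} there. It is smooth in $(t,x)$, and then in $z$ by the equations.

For (2), take $t_0=0$ and
\[
U^a=U+\chi(t)\sum_{j\le n}\frac{t^j}{j!}\p_t^j(\tilde U-U)(0),\qquad g=1_{t>0}\big(\cN_0(U)-\cN_\eps(U^a)\big).
\]
For small $\mu$, the function $U^a$ is a background. Since $U$ and $\tilde U$ are solutions, the time derivatives of order less than $n$ of $\cN_0(U)$ and of $\cN_\eps(U^a)$ vanish at $t=0$. Hence $g\in\cY^{n_0}$ and $|g|_{n_0}\le C(\mu+\eps^2)$. Proposition \ref{prop:NM} gives a solution $U^a+V$ of \eqref{eq:NS} on $[0,T]$ with initial value $\tilde U(0)$ and $\|V\|_6\le C(\mu+\eps^2)$. It extends $\tilde U$, because strong solutions of the Navier--Stokes--Boussinesq equations are unique.
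\end{proof}

\end{document}
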